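\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{deff}{Definition}
\newtheorem*{assump}{Assumptions}
\theoremstyle{plain}
\newtheorem{thrm}[deff]{Theorem}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{lemma}[deff]{Lemma}
\newtheorem{coro}[deff]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\jr}{\langle\rho\rangle}
\newcommand{\lv}{\mathsf l}
\newcommand{\rv}{\mathsf r}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stability with curved and moving boundaries]{On the stability of finite difference schemes with curved and moving boundaries}
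\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Kreiss theorem on strong (GKS) stability to boundaries that are curved, move in time and cut a Cartesian grid in an arbitrary way. We consider explicit constant coefficient schemes with geometrically regular symbol, in any dimension, with any local boundary closure. Strong stability is shown to be equivalent to a Kreiss-Lopatinskii condition for each flat problem obtained by zooming in on the boundary, and to imply the semigroup estimate. The scheme need not be dissipative, and glancing modes are allowed. The main tool is a Kreiss-Lopatinskii function, which replaces the determinant and is continuous up to zero damping, uniformly with respect to the boundary. On the line, the stable boundary speeds form an open set, characterized for scalar schemes by the absence of normal modes. The inverse Lax-Wendroff procedure is stable for moving boundaries, whereas a simplified variant can be stable for every fixed position of the boundary and unstable when it moves.
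\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

We study finite difference schemes on a fixed Cartesian grid, for linear hyperbolic equations whose boundary is curved, or moves, or both. The model problem is
\[
\partial_t u+a\cdot\nabla u=0\quad\text{in }\{(t,x)\in\R\times\R^d:\ \Phi(t,x)>0\},
\]
with a numerical boundary condition at the grid points close to $\{\Phi=0\}$. The question is to determine which of these conditions are stable.

For a fixed flat boundary aligned with the grid, the answer is the theorem of Gustafsson, Kreiss and Sundstr\"om \cite{GKS}: strong stability is equivalent to the Uniform Kreiss-Lopatinskii Condition. Michelson \cite{Mic} treated dissipative schemes in several dimensions, and Coulombel \cite{Cou13} a wide class of non-dissipative schemes on the half-line. Initial data were included by Wu \cite{Wu}, Coulombel and Gloria \cite{CG} and Coulombel \cite{Cou15}. Boutin, Le Barbenchon and Seguin \cite{BLS1,BLS2} made the criterion easy to check. They use an intrinsic Kreiss-Lopatinskii determinant, continuous up to the unit circle, and compute its winding number.

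However, the high order boundary conditions to which such tests are applied were designed for other geometries. The inverse Lax-Wendroff procedure and its simplified variants are meant for curved and moving boundaries \cite{TS10,TS11,DDJ}. The usual stability analysis freezes the offset $\sigma$ between the boundary and the nearest grid point, and tests the half-line problem for every $\sigma$, see \cite{VS,LSZ,DDJ,BLS1}. But $\sigma$ changes by an amount of order one between neighbouring boundary points, or consecutive time steps, however fine the grid. Instabilities of embedded boundaries were analysed for the wave equation by Kreiss, Petersson and Ystr\"om \cite{KPY}, who control them by artificial dissipation. Recently, Ciallella \cite{Cia} found discontinuous Galerkin closures that are stable in one dimension and unstable along a tilted line. For moving overset grids, Islam and Sharan \cite{IS} rely on computed Floquet multipliers. To our knowledge, the literature contains no counterpart of the Kreiss theorem for such boundaries.

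There are two obstacles. First, a flat boundary of irrational slope, or a point moving at an irrational speed, gives a non-periodic problem. Tangential Fourier analysis does not reduce it to finite dimension, and there is no determinant. Second, strong stability only provides a damping of order $\Delta t$ per step. The errors made by a cut-off are absorbed only if its support is macroscopic, and on that scale a curved boundary is many cells away from its tangent.

The present work proves the Kreiss theorem in this setting (Theorem~\ref{th:main}). We replace the determinant by a \emph{Kreiss-Lopatinskii function} of the damping. The key result (Theorem~\ref{th:cont}) is that this function hardly changes when the damping is raised from the order $\Delta t$ to a small fixed value, at which localization is elementary. No Kreiss symmetrizer is constructed. For a boundary moving on the line, we deduce that stability depends only on the range of its speed (Theorem~\ref{th:speed}). The test with frozen offsets is then justified for slow motions, and we show that it fails in general.

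Several ingredients are borrowed. The flat problems are limit operators in the sense of \cite{RRS}, and the fact that no uniformity has to be assumed is in the spirit of Lindner and Seidel \cite{LS}. The trace estimate uses the division argument of Malgrange \cite{Mal}. The key step uses defect measures, as in G\'erard \cite{Ger}, to exploit the group velocity interpretation of Trefethen \cite{Tre}.

The rest of this section sets the framework. Section~\ref{sec:main} introduces the Kreiss-Lopatinskii function and states the main results, and Section~\ref{sec:proof} proves the two general theorems. Section~\ref{sec:line} treats moving boundaries on the line and gives examples.

\subsection{Notations and assumptions}

Let $D=1+d$. Grid points are written $y=(n,j)\in\Z^D$, and $u(y)=u^n_j\in\C^N$. We denote by $\|u\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar product of $\ell^2(\Z^D)$, and by $\|u^n\|$ the norm of $\ell^2(\Z^d)$. We set $\hat u(\theta)=\sum_y u(y)e^{iy\cdot\theta}$ for $\theta=(\omega,\xi)$ in the torus $\T^D$, which carries the normalized measure. The interior scheme is $Pu=0$, with
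\[
(Pu)^n_j=u^n_j-\sum_{|k|\le r}A_ku^{n-1}_{j-k},\qquad P(\theta)=I-e^{i\omega}A(\xi),\qquad A(\xi)=\sum_{|k|\le r}A_ke^{ik\cdot\xi}.
\]
Multistep schemes take this form by stacking time levels. We fix a compact set $\cN\subset\{\nu\in\R^D:0<|\nu|\le1\}$, which will contain the space-time normals to the boundary.

\begin{assump}
The scheme is
\begin{enumerate}[label=(H\arabic*)]
\item \emph{von Neumann stable}: the spectral radius of $A(\xi)$ is at most $1$ for $\xi\in\R^d$;
\item \emph{geometrically regular}: near each $\xi_0\in\R^d$ there is an analytic invertible matrix $E(\xi)$ such that $EAE^{-1}=\operatorname{diag}(\Lambda_1,\dots,\Lambda_{N'},A')$, where the $\Lambda_l$ are scalar and $A'$ has spectral radius less than $1$;
\item \emph{non-degenerate}: $\det P$ does not vanish identically on any real line with direction in $\cN$.
\end{enumerate}
\end{assump}

Assumption (H2) is of the type used in \cite{Cou13}. It holds when the eigenvalues of modulus one are simple, and is preserved by direct sums and changes of basis. It therefore covers all scalar multistep schemes satisfying the root condition, in any dimension, and one-dimensional systems discretized with such schemes on each characteristic field. It excludes the conical crossings of multidimensional systems such as acoustics. Assumption (H3) only rules out modes that glance along a whole line of frequencies. It holds for dissipative schemes when no normal is purely temporal. It holds for all normals for the leap-frog scheme with Courant number in $(0,1)$, or, in the plane, with Courant numbers $0<\lambda_1<\lambda_2<1-\lambda_1$.

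We now describe the boundary, in grid units. A constant $w\ge1$ is fixed.

\begin{deff}\label{def:pb}
A \emph{problem of curvature $h\in[0,1]$} consists of a function $\rho:\R^D\to\R$ and an operator
\[
(Lu)^n_j=u^n_j-\sum_{|k|\le r}A_k(n,j)\,u^{n-1}_{j-k},\qquad |A_k(n,j)|\le w,
\]
such that
\begin{enumerate}[label=(\alph*)]
\item $|\nabla\rho|\le1$, $\nabla\rho$ is $h$-Lipschitz, and $\nabla\rho\in\cN$ wherever $h|\rho|\le1$;
\item $A_k(y)=A_k$ where $\rho(y)>w$, and $A_k(y)=0$ where $\rho(y)<-w$.
\end{enumerate}
The problem is \emph{flat} if $h=0$. A \emph{discretization} is a sequence $(L^q)$ of problems with curvatures $h_q\to0$.
\end{deff}

Suppose that $\Phi$ has a bounded Lipschitz gradient, bounded away from zero where $|\Phi|$ is small, and that $\Delta t/\Delta x$ is fixed. Then one takes $\rho(n,j)=c\,\Phi(n\Delta t,x_0+j\Delta x)/\Delta x$, and $h$ is a constant multiple of $\Delta x$. The unknown is extended by zero outside the domain, and ghost values are eliminated. Nothing but boundedness is required of the coefficients in the region $|\rho|\le w$. Unless stated otherwise, constants depend only on the interior scheme, $\cN$ and $w$.

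\subsection{Strong stability}

Let $T=I-L$. For a \emph{damping} $\gamma\ge0$, set $L_\gamma=e^{-\gamma n}Le^{\gamma n}=I-e^{-\gamma}T$, and define $P_\gamma$ likewise. The \emph{causal inverse} $L_\gamma^{-1}=\sum_{l\ge0}e^{-\gamma l}T^l$ acts on sequences vanishing for $n\ll0$: it amounts to running the scheme. Traces are measured with the weight
\[
b=\min\big(1,(W+1-|\rho|)_+\big),\qquad W=w+r+1 .
\]

\begin{deff}\label{def:stab}
A discretization is \emph{strongly stable} if there are $C,\alpha_0,q_0$ such that, for $q\ge q_0$, all $\gamma\in(0,1]$ with $\gamma\ge\alpha_0h_q$ and all finitely supported $F,g$, the sequence $v=(L^q_\gamma)^{-1}(F+bg)$ satisfies
\[
\sqrt\gamma\,\|v\|+\|bv\|\le C\big(\gamma^{-1/2}\|F\|+\|g\|\big).
\]
It satisfies the \emph{semigroup estimate} if, in the same range, $v=(L^q_\gamma)^{-1}(f+F+bg)$ satisfies
\[
\sup_n\|v^n\|+\sqrt\gamma\,\|v\|+\|bv\|\le C\Big(\sum_n\|f^n\|+\gamma^{-1/2}\|F\|+\|g\|\Big).
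\]
\end{deff}

With $\gamma=\alpha\Delta t$, the first inequality is the estimate of \cite{GKS}. In the second one, an initial datum is a source $f$ supported at $n=0$. It then gives $\|u^n\|\le Ce^{\alpha n\Delta t}\|u^0\|$ for the homogeneous scheme.

\section{The Kreiss-Lopatinskii function}\label{sec:main}

\subsection{Tangent problems and the Kreiss-Lopatinskii condition}

\begin{deff}
A \emph{tangent problem} of a discretization is a pointwise limit, along a subsequence, of translates $\big(\rho^q(\cdot+y_q),A^q_k(\cdot+y_q)\big)$, with $y_q\in\Z^D$ and $\rho^q(y_q)$ bounded.
\end{deff}

Tangent problems are flat, with normal in $\cN$. In general they are not periodic.

\begin{deff}
Let $K(L,\gamma)\in[0,\infty]$ be the norm on $\ell^2$ of the matrix $bL_\gamma^{-1}b$. The \emph{Kreiss-Lopatinskii function} is
\[
\Delta(L,\gamma)=\frac1{1+K(L,\gamma)}\in[0,1].
\]
A flat problem satisfies the \emph{Kreiss-Lopatinskii condition} if $\Delta(L,0)\ne0$.
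\end{deff}

The condition says that square summable boundary data produce square summable traces. For a fixed boundary aligned with the grid, this is the boundary estimate expressed by the classical Uniform Kreiss-Lopatinskii Condition, and $\gamma$ corresponds to $\log|z|$.

The number $K(L,\gamma)$ is the supremum of the norms of finite submatrices. It is thus lower semicontinuous in $\gamma$ and in the problem, for pointwise convergence. It is invariant under translations. It is also nonincreasing in $\gamma$. Indeed, for $v=L_\gamma^{-1}bg$, causality gives
\[
\sum_{n\le n_1}\|(bv)^n\|^2\le K(L,\gamma)^2\sum_{n\le n_1}\|g^n\|^2,
\]
and one multiplies by $e^{-2\varepsilon n_1}$ and sums over $n_1$ to reach the damping $\gamma+\varepsilon$. In particular $K(L,0)=\sup_{\gamma>0}K(L,\gamma)$.

\subsection{Main results}

Assumptions (H1)--(H3) are in force from now on.

\begin{thrm}[Kreiss theorem for curved and moving boundaries]\label{th:main}
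For any discretization, the following statements are equivalent:
\begin{enumerate}[label=(\roman*)]
\item it is strongly stable;
\item it satisfies the semigroup estimate;
\item every tangent problem satisfies the Kreiss-Lopatinskii condition;
\item $\Delta(L,0)$ has a positive lower bound on the set of tangent problems.
\end{enumerate}
\end{thrm}

The proof rests on the next result. It plays the role of the continuous extension of the determinant to the unit circle. It is uniform with respect to the closure and to the slope, and tolerates curvature.

\begin{thrm}[Continuity of the Kreiss-Lopatinskii function]\label{th:cont}
For every $\varepsilon>0$ there is $\delta_0\in(0,1]$ such that every problem of curvature $h$ satisfies
\[
|\Delta(L,\gamma)-\Delta(L,\delta)|\le\varepsilon\quad\text{whenever}\quad 0<\gamma,\delta\le\delta_0,\quad h\le\delta_0\min(\gamma,\delta).
\]
\end{thrm}

\subsection{The case of a boundary moving on the line}\label{sec:speed}

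Let $d=1$, and let the domain be $x>\mathsf x(t)$. In grid units, the boundary is at $X(n)=x_0+\mathsf x(n\Delta t)/\Delta x$, and its \emph{speed} is $s=\mathsf x'\Delta t/\Delta x$. Let $\cI$ be a compact interval such that (H3) holds in the directions $(-s,1)$, $s\in\cI$. We take $\rho=c\,(j-X(n))$ with $c>0$ small. The first grid point of the domain and the offset are
\[
J_n=\lceil X(n)\rceil,\qquad \sigma_n=J_n-X(n).
\]
We fix a \emph{closure rule}. This means that $A_k(n,j)$ is a given function of the integers $j-J_{n-l}$, and a continuous function of the offsets $\sigma_{n-l}\in[0,1]$, for $0\le l\le l_0$. It equals $A_k$ for $j-J_n\gg0$ and $0$ for $j-J_n\ll0$.

A \emph{uniform motion} of speed $s$ is the flat problem defined by the rule for $X(n)=x+sn$, with $x\in\R$. We allow either $J_n=\lceil X(n)\rceil$ for all $n$, or $J_n=\lfloor X(n)\rfloor+1$ for all $n$. Let $\cS$ be the set of the speeds $s\in\cI$ whose uniform motions all satisfy the Kreiss-Lopatinskii condition.

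\begin{thrm}[Stable speeds]\label{th:speed}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The set $\cS$ is open in $\cI$. A compact interval $\cI'\subset\cI$, not reduced to a point, lies in $\cS$ if and only if $K(\cdot,0)$ is bounded on the uniform motions with rational speed in $\cI'$.
\item Suppose that the speed is a Lipschitz function of $t$ with values in $\cI$, and is monotone on each piece of a partition of $\R$ into intervals of length bounded below. Then all the discretizations with $\Delta x\to0$ and arbitrary grid positions $x_0$ are strongly stable if and only if the closure of the range of the speed lies in $\cS$.
\end{enumerate}
\end{thrm}

For a rational speed $a/l$, $l$ time steps followed by a shift of $a$ cells form a time-independent scheme on the half-line. So the theorem reduces the question to a family of classical problems. The test with frozen offsets is the statement $0\in\cS$. Since $\cS$ is open, this test does prove stability for all sufficiently slow motions as in (b).

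\section{Proof of Theorems \ref{th:main} and \ref{th:cont}}\label{sec:proof}

Set $W_1=W+r+2$ and $\jr=1+|\rho|$. We call \emph{layer} the set $\{|\rho|\le W_1\}$, and say that $v$ is \emph{one-sided} if it vanishes where $\rho<-W_1$. We fix a smooth real function $\chi$, supported in $[-1,1]^D$, with $\sum_{a\in\Z^D}\chi(\cdot-a)^2=1$. For $R\ge1$, the functions $\chi_a=\chi(\cdot/R-a)$ form the \emph{partition at scale $R$}. They satisfy
\begin{equation}\label{eq:comm}
\sum_a\|[P_\gamma,\chi_a]v\|^2\le CR^{-2}\|v\|^2 .
\end{equation}
The reflection $y\mapsto-y$ turns $P^*$ into a scheme with symbol $P(-\theta)^*$, which satisfies (H1)--(H3). Hence the next two lemmas also hold for $P^*$.

\subsection{Traces and energy}

\begin{lemma}\label{lem:trace}
There is an integer $M\ge1$ such that, in curvature $h$, every one-sided $v\in\ell^2$ satisfies
\[
\|\jr^{-M}v\|\le C\big(\|Pv\|+\sqrt h\,\|v\|\big).
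\]
\end{lemma}

\begin{proof}
\textbf{Flat case.} Let $\ell$ be affine with gradient $\nu\in\cN$, and let $v$ be finitely supported in $\{\ell\ge0\}$. For $\theta\in\T^D$, put $V(\zeta)=\sum_yv(y)e^{iy\cdot\theta+i\zeta\ell(y)}$. Then $G(\zeta)=P(\theta+\zeta\nu)V(\zeta)$ is the same transform of $Pv$.

Let $p(\zeta)=\det P(\theta+\zeta\nu)$. By (H3), we may choose a circle $|\zeta|=R_0\in(2,3)$ on which $p$ has no zero. The same circle works for nearby $(\theta,\nu)$, with the same number of zeros inside. By compactness and the minimum principle, $p=p_0p_1$, where $p_0$ is a monic polynomial of degree at most $m$ and $|p_1|\ge c$ on $|\zeta|\le2$. Here $m$ and $c>0$ do not depend on $(\theta,\nu)$.

For $0<\eta\le1$, the mean of $\log|p|$ on the circle $|\zeta-i\eta|=\eta$ is therefore at least $m\log\eta-C$. Since $\log|V|$ is subharmonic and $|pV|\le C|G|$, Jensen's inequality gives
\[
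|V(i\eta)|^2\le C\eta^{-2m}\int_0^{2\pi}|G(i\eta+\eta e^{it})|^2\,dt .
\]
We integrate in $\theta$. As $Pv$ is supported in $\{\ell\ge-r-1\}$, Parseval's identity yields $\|e^{-\eta\ell}v\|\le C\eta^{-m}\|Pv\|$. Squaring, multiplying by $\eta^{2m+1}$ and integrating over $(0,1)$, we get
\[
\|(1+\ell)^{-M}v\|\le C\|Pv\|,\qquad M=m+1.
\]
By density, this proves the case $h=0$.

\textbf{Curved case.} Use the partition at scale $R=h^{-1/2}$. On the support of $\chi_a$, the function $\rho$ differs by at most $D/2$ from its first order Taylor polynomial $\rho_a$ at $Ra$. If $h|\rho(Ra)|\le1$, the flat case with $\ell=\rho_a+W_1+D$ gives $\|\jr^{-M}\chi_av\|\le C\|P\chi_av\|$. Otherwise $\jr\ge cR$ on the support, so $\|\jr^{-M}\chi_av\|\le CR^{-1}\|\chi_av\|$. Summing the squares and using \eqref{eq:comm} ends the proof.
\end{proof}

For $0<\gamma\le1$, we introduce the norms
\begin{align*}
[v]_\gamma&=\sup_n\|v^n\|+\sqrt\gamma\,\|v\|+\|\jr^{-M}v\|,\\
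[F]'_\gamma&=\inf_{F=F_1+F_2+F_3}\Big(\sum_n\|F_1^n\|+\gamma^{-1/2}\|F_2\|+\|\jr^MF_3\|\Big).
\end{align*}
Note that $\sum_n|\langle v^n,F^n\rangle|\le[v]_\gamma[F]'_\gamma$, that $[v]_\gamma\le3\|v\|$ and that $\|F\|\le[F]'_\gamma$.

\begin{lemma}\label{lem:energy}
The powers of $A(\xi)$ are uniformly bounded. If $0<\gamma\le1$ and $h\le\gamma$, every one-sided $v\in\ell^2$ satisfies $[v]_\gamma\le C[P_\gamma v]'_\gamma$.
\end{lemma}

\begin{proof}
There is a smooth periodic matrix $S(\xi)>0$ with $A^*SA\le S$. Locally one takes $E^*\operatorname{diag}(I,S')E$, with $S'$ constant and adapted to $A'$, and one sums with a partition of unity. This bounds the powers.

Let $F=P_\gamma v$. Since $v^n-F^n=e^{-\gamma}Av^{n-1}$, we have
\[
\|v^n\|_S^2-e^{-2\gamma}\|v^{n-1}\|_S^2\le\|v^n\|_S^2-\|v^n-F^n\|_S^2\le2\Re\langle Sv^n,F^n\rangle .
\]
The Fourier coefficients of $S$ decay rapidly and $\rho$ is $1$-Lipschitz, so $[Sv]_\gamma\le C[v]_\gamma$. Summing in $n$, we see that $Y=\sup_n\|v^n\|+\sqrt\gamma\|v\|$ satisfies $Y^2\le C[v]_\gamma[F]'_\gamma$. Moreover $\|Pv\|\le\|F\|+C\gamma\|v\|$, so Lemma~\ref{lem:trace} gives $[v]_\gamma\le C(Y+[F]'_\gamma)$. These two inequalities imply the result.
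\end{proof}

Let $g$ be finitely supported and $v=L_\gamma^{-1}bg$. Then $v=bg$ where $\rho<-W$. Hence $v$ is one-sided, and $|v|\le|bv|+|g|$ where $\rho\le W$. By Definition~\ref{def:pb}(b), the sequences $(P-L)v$ and $P_\gamma v=bg+e^{-\gamma}(P-L)v$ are supported in the layer, and
\begin{equation}\label{eq:source}
\|(P-L)v\|+\|P_\gamma v\|\le C\big(1+K(L,\gamma)\big)\|g\| .
\end{equation}
The same holds for $z=(L_\gamma^{-1})^*bg$, with $P^*$ and $L^*$ in place of $P$ and $L$.

\begin{prop}\label{pr:full}
If $0<\gamma\le1$, $h\le\gamma$ and $K=K(L,\gamma)<\infty$, then
\[
[L_\gamma^{-1}F]_\gamma\le C(1+K)[F]'_\gamma
\]
for all finitely supported $F$. In particular, $L_\gamma^{-1}$ is bounded on $\ell^2$.
\end{prop}

\begin{proof}
Let $z=(L_\gamma^{-1})^*bg$. It vanishes for large $n$, and $P_\gamma^*z\in\ell^2$ by \eqref{eq:source}. As the powers of $A$ are bounded, $z\in\ell^2$. Lemma~\ref{lem:energy} gives $[z]_\gamma\le C(1+K)\|g\|$. For $v=L_\gamma^{-1}F$ we have $\langle bv,g\rangle=\langle F,z\rangle$, whence $\|bv\|\le C(1+K)[F]'_\gamma$.

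Let $F_-$ be the restriction of $F$ to $\{\rho<-W\}$. Then $\tilde v=v-F_-$ is the restriction of $v$ to $\{\rho\ge-W\}$, and
\[
P_\gamma\tilde v=F-L_\gamma F_-+e^{-\gamma}(P-L)\tilde v .
\]
The last term is supported in the layer and has norm at most $C\|bv\|$. As above, $\tilde v\in\ell^2$, and Lemma~\ref{lem:energy} applies. We conclude using $[F_-]_\gamma+[L_\gamma F_-]'_\gamma\le C[F]'_\gamma$.
\end{proof}

For a flat problem with $K=K(L,0)<\infty$, we may let $\gamma\to0$. Then $u=L^{-1}(f+g)$ satisfies
\begin{equation}\label{eq:flat}
\sup_n\|u^n\|+\|\jr^{-M}u\|\le C(1+K)\Big(\sum_n\|f^n\|+\|\jr^Mg\|\Big).
\end{equation}
In particular $\|T^l\|\le C(1+K)$ for all $l$, and the Kreiss-Lopatinskii condition does not depend on the width of the layer.

\subsection{Orthogonality of forward and backward waves}

The following statement does not involve the closure. It is our substitute for the continuity of the stable subspace.

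\begin{prop}\label{pr:green}
For every $\varepsilon>0$ there is $\delta_0\in(0,1]$ with the following property. Let $0<\gamma,\delta\le\delta_0$ and $h\le\delta_0\min(\gamma,\delta)$. Let $v,z\in\ell^2$ be one-sided, with $\phi=P_\gamma v$ and $\psi=P_\delta^*z$ supported in the layer. Then
\[
|\langle\phi,z\rangle-\langle v,\psi\rangle|\le\varepsilon\|\phi\|\,\|\psi\| .
\]
\end{prop}

\begin{proof}
Suppose not. There is a sequence of counterexamples with $\|\phi\|=\|\psi\|=1$, $\gamma,\delta\to0$ and $h/\gamma_*\to0$, where $\gamma_*=\min(\gamma,\delta)$. We may assume $h>0$. We omit the index and extract subsequences freely.

\smallskip
\textbf{Step 1: reduction to one normal.}
Use the partition at scale $R=(h\gamma_*)^{-1/2}$, so that $hR\to0$ and $\gamma_*R\to\infty$. Let
\[
\Omega_a=\langle\chi_a\phi,\chi_az\rangle-\langle\chi_av,\chi_a\psi\rangle .
\]
Let $Q_a$ be the sum of the squares of
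\[
\|\chi_a\phi\|,\qquad\|\jr^{-M}\chi_av\|,\qquad\sqrt\gamma\,\|\chi_av\|,\qquad\sqrt\gamma\,R\,\|[P_\gamma,\chi_a]v\|,
\]
and of the four analogous quantities for $\psi$, $z$, $\delta$ and $P_\delta^*$. We have $|\sum\Omega_a|>\varepsilon$, while $\sum Q_a\le C$ by Lemma~\ref{lem:energy} and \eqref{eq:comm}. So $|\Omega_a|>\varepsilon Q_a/C$ for some $a$.

Multiply $v,z,\phi,\psi$ by $\chi_a/\sqrt{Q_a}$ and keep their names. Now
\begin{gather}
\|\phi\|,\ \|\psi\|,\ \|\jr^{-M}v\|,\ \|\jr^{-M}z\|\le1,\qquad|\langle\phi,z\rangle-\langle v,\psi\rangle|\ge\varepsilon/C,\label{eq:norm}\\
(1+\|v\|)\,\|P_\gamma v-\phi\|\to0,\qquad(1+\|z\|)\,\|P_\delta^*z-\psi\|\to0,\label{eq:err}
\end{gather}
the quantities in \eqref{eq:err} being at most $2/(\gamma_*R)$. The supports lie in a cube of side $2R$ that meets the layer. As $hR\to0$, the gradient $\nabla\rho$ converges to some $\nu\in\cN$, uniformly on the cube.

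\smallskip
\textbf{Step 2: analytic densities along the normal lines.}
For $f\in\{v,z,\phi,\psi\}$ and $g\in\{\phi,\psi\}$, define the matrices
\[
c^{fg}(\alpha)=\lim\sum_yf(y+\alpha)g(y)^*,\qquad\alpha\in\Z^D .
\]
The sums are $O((1+|\alpha|)^M)$ by \eqref{eq:norm}, and $c^{fg}(\alpha)=0$ if $\nu\cdot\alpha<-2W_1$. Thus $\hat f\hat g^*$ converges, as a distribution on $\T^D$, to $\mu^{fg}=\sum_\alpha c^{fg}(\alpha)e^{i\alpha\cdot\theta}$. For $\zeta=t+i\eta$, consider
\[
\mu^{fg}(\zeta)=\sum_\alpha c^{fg}(\alpha)e^{i\alpha\cdot(\theta+\zeta\nu)} .
\]
Since $\rho(y+\alpha)-\rho(y)\to\nu\cdot\alpha$ uniformly on the cube, this series is the limit, coefficient by coefficient, of
\[
\widehat{e^{i\zeta\rho}f}\ \big(\widehat{e^{i\bar\zeta\rho}g}\big)^*.
\]
The $L^1$ norm of this product is at most $\|e^{-\eta\rho}f\|\,\|e^{\eta\rho}g\|$. Hence, if $f\in\{\phi,\psi\}$, then $\mu^{fg}(\zeta)$ is a measure of mass at most $Ce^{C|\eta|}$ for every $\zeta$. If $f\in\{v,z\}$, it is a measure of mass at most $C\eta^{-M}e^{C\eta}$ for $\eta>0$.

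These measure-valued maps are locally bounded and have holomorphic Fourier coefficients, so they are holomorphic. Their ranges are separable, and thus lie in $L^1(\pi)$ for a single probability measure $\pi$ on $\T^D$. Expanding in power series, after mapping the half-plane onto the disk, we obtain densities
\[
\mu^{fg}(\zeta)=H^{fg}_\theta(\zeta)\,\pi(d\theta).
\]
For $\pi$-almost every $\theta$, the function $H^{fg}_\theta$ is entire if $f\in\{\phi,\psi\}$, and holomorphic in $\eta>0$ otherwise.

From now on, functions of the frequency are evaluated at $\theta+\zeta\nu$, and $G^\sharp(\zeta)=G(\bar\zeta)^*$. By \eqref{eq:err}, the Fourier coefficients satisfy $P\mu^{vg}=\mu^{\phi g}$ and $P^*\mu^{zg}=\mu^{\psi g}$. So for almost every $\theta$,
\begin{equation}\label{eq:leaf}
PH^{vg}_\theta=H^{\phi g}_\theta,\qquad P^\sharp H^{zg}_\theta=H_\theta^{\psi g},\qquad
\begin{pmatrix}H_\theta^{\phi\phi}&H_\theta^{\phi\psi}\\H_\theta^{\psi\phi}&H_\theta^{\psi\psi}\end{pmatrix}\ge0\ \text{ on }\R .
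\end{equation}
The last property is inherited from the products above when $\zeta$ is real. It implies $H^{\psi\phi}_\theta=(H^{\phi\psi}_\theta)^\sharp$.

We claim that, for $a\in C_c^\infty(\T^D\times\R)$,
\begin{equation}\label{eq:disint}
\int\big\langle H^{fg}_\theta(\cdot+i0),a(\theta,\cdot)\big\rangle\,\pi(d\theta)=\Big\langle\mu^{fg},\int_\R a(\cdot-t\nu,t)\,dt\Big\rangle,
\end{equation}
where the brackets denote the action of distributions. By Fubini's theorem, this holds with $H^{fg}_\theta(\cdot+i\eta)$ and $\mu^{fg}(i\eta)$ for $\eta>0$. The right-hand side converges as $\eta\to0$, by the support and growth of $c^{fg}$.

For the left-hand side, let $B(\theta)$ be the integral of $\eta^M|H^{fg}_\theta|$ over a large rectangle $\{|t|<t_1,\ 0<\eta<2\}$. Then $B\in L^1(\pi)$. By the mean value property, $|H^{fg}_\theta|\le CB(\theta)\eta^{-M-2}$ for $|t|<t_1-1$ and $\eta<1$. Under such a bound the boundary value exists, and the brackets are $O(B(\theta))$ uniformly in $\eta$, see \cite[Thm 3.1.11]{Hor} and its proof. Dominated convergence gives \eqref{eq:disint}.

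\smallskip
\textbf{Step 3: the waves radiate.}
Cover $\T^D$ by finitely many open sets $U$ on which the reduction (H2) holds. On $U$, each eigenvalue $\Lambda$ among the $\Lambda_l$ has an analytic left eigenvector $\lv$, a row of $E$, and an analytic right eigenvector $\rv$, a column of $E^{-1}$. With $p=1-e^{i\omega}\Lambda$,
\begin{equation}\label{eq:inverse}
\lv P=p\,\lv,\qquad P\rv=p\,\rv,\qquad P^{-1}=\sum_\Lambda\frac{\rv\,\lv}{p}+\text{an analytic matrix}.
\end{equation}
By (H1), $\Re(1-e^{i\omega-\gamma}\Lambda)\ge0$. Hence $\Re\big(\lv\,\hat v\,(\widehat{P_\gamma v})^*\,\lv^*\big)\ge0$ on $U$. Passing to the limit with \eqref{eq:err}, and arguing in the same way for $z$, we find
\[
\Re(\lv\,\mu^{v\phi}\,\lv^*)\ge0,\qquad\Re(\rv^*\mu^{z\psi}\,\rv)\ge0\qquad\text{in }\mathcal D'(U).
\]

Apply \eqref{eq:disint} to the products of $a_1(\theta)a_2(t)$ with the entries of these eigenvectors at $\theta+t\nu$. Here $a_1,a_2\ge0$ are supported in a ball and in an interval on which $\theta+t\nu\in U$. The function $a_1$ is arbitrary, and countably many balls, intervals and functions $a_2$ are enough. With \eqref{eq:leaf}, we obtain for almost every $\theta$, on the open set $\{t:\theta+t\nu\in U\}$,
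\begin{equation}\label{eq:rad}
\Re\frac{x_1}{p}(t+i0)\ge0,\qquad\Re\frac{x_2}{p^\sharp}(t+i0)\ge0,\qquad\text{where}\quad x_1=\lv H_\theta^{\phi\phi}\lv^\sharp,\quad x_2=\rv^\sharp H_\theta^{\psi\psi}\rv .
\end{equation}

We use an elementary fact: if $G$ is meromorphic near $t_0\in\R$ and $\Re G(t+i0)\ge0$, then $G$ has at most a simple pole at $t_0$, with residue in $i[0,\infty)$. Indeed, let $\sum c_l(\zeta-t_0)^{-l}$ be the polar part. A nonnegative distribution is a measure. Local integrability forces $\Re c_l=0$ for all $l$. The real part of the polar part is then a combination of derivatives of the Dirac mass. This forces $c_l=0$ for $l\ge2$, and the remaining atom is $\pi\Im c_1\ge0$.

Let $t_0$ be a real zero of $p$. Its order $\kappa$ is finite by (H3), and we write $p\sim c(\zeta-t_0)^\kappa$. The functions $x_1,x_2$ are nonnegative on $\R$, so their orders $\kappa_1,\kappa_2$ at $t_0$ are even or infinite. By \eqref{eq:rad}, $\kappa_1,\kappa_2\ge\kappa-1$. They cannot both equal $\kappa-1$, for then $1/c$ and $1/\bar c$ would both lie in $i(0,\infty)$. By parity, $\kappa_1+\kappa_2\ge2\kappa$.

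The positivity in \eqref{eq:leaf} gives $|\lv H^{\phi\psi}_\theta\rv|^2\le x_1x_2$ on $\R$. So $\lv H^{\phi\psi}_\theta\rv$ vanishes at $t_0$ to order at least $\kappa$. By \eqref{eq:inverse}, for almost every $\theta$ the meromorphic function
\[
Y_\theta=\tr\big(P^{-1}H^{\phi\psi}_\theta\big)
\]
has no real pole.

\smallskip
\textbf{Conclusion.}
By \eqref{eq:leaf}, $\tr H_\theta^{v\psi}=Y_\theta$ and $\tr H_\theta^{z\phi}=Y_\theta^\sharp$ in the upper half-plane. Apply \eqref{eq:disint} with a real function $a(t)$ of integral one. As $Y_\theta$ has no real pole, we get
\[
\lim\langle v,\psi\rangle=\iint a(t)\,Y_\theta(t)\,dt\,\pi(d\theta),\qquad
\lim\langle z,\phi\rangle=\iint a(t)\,\overline{Y_\theta(t)}\,dt\,\pi(d\theta).
\]
Thus $\langle\phi,z\rangle-\langle v,\psi\rangle\to0$, which contradicts \eqref{eq:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cont}]
Let $\varepsilon_1>0$, and take $\delta_0\le\varepsilon_1$ as in Proposition~\ref{pr:green} for $\varepsilon_1$. Write $K_\gamma=K(L,\gamma)$.

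Suppose first that $K_\gamma$ and $K_\delta$ are finite. For finitely supported $g,g'$, the sequences $v=L_\gamma^{-1}bg$ and $z=(L_\delta^{-1})^*bg'$ belong to $\ell^2$, and
\begin{align*}
\big\langle(bL_\delta^{-1}b-bL_\gamma^{-1}b)g,g'\big\rangle&=\langle(L_\gamma-L_\delta)v,z\rangle\\
&=\langle P_\gamma v,z\rangle-\langle v,P_\delta^*z\rangle+(e^{-\gamma}-e^{-\delta})\langle(L-P)v,z\rangle .
\end{align*}
By Proposition~\ref{pr:green}, \eqref{eq:source} and Lemma~\ref{lem:energy}, this is at most $C\varepsilon_1(1+K_\gamma)(1+K_\delta)\|g\|\|g'\|$ in modulus. Dividing by $(1+K_\gamma)(1+K_\delta)$ gives $|\Delta(L,\gamma)-\Delta(L,\delta)|\le C\varepsilon_1$.

Suppose now that $K_\gamma=\infty$ and $K_\delta<\infty$, so that $\gamma<\delta$. The set of $\gamma'\in[\gamma,\delta]$ with $K_{\gamma'}<\infty$ is an interval. It is relatively open, by Proposition~\ref{pr:full} and a Neumann series of causal operators. It is therefore of the form $(\gamma_1,\delta]$, and $K_{\gamma'}\to\infty$ as $\gamma'\downarrow\gamma_1$ by lower semicontinuity. The first case, applied to $\gamma'$ and $\delta$, gives $\Delta(L,\delta)\le C\varepsilon_1$. If both numbers are infinite, there is nothing to prove.
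\end{proof}

\subsection{From the tangent problems to the discretization}

To the flat problems we add two trivial ones, $(\rho,L)=(+\infty,P)$ and $(-\infty,I)$, for which $b=0$ and $K=0$. The resulting space $\mathcal F$ is compact and metrizable for pointwise convergence, and $\Z^D$ acts on it by translations.

\begin{prop}\label{pr:local}
Suppose that $K(L,0)\le K_0$ for all tangent problems of a discretization. Then there are $\alpha_0\ge1$, $K_1$ and $q_0$ such that $K(L^q,\gamma)\le K_1$ for $q\ge q_0$ and all $\gamma>0$ with $\gamma\ge\alpha_0h_q$.
\end{prop}

\begin{proof}
Let $B$ be a matrix on $\Z^D$ whose entries vanish at distance greater than $R$ from the diagonal. Tiling $\Z^D$ by cubes $Q$ of side $R$, we have $\|B\|\le C_D\sup_Q\|B1_Q\|$, with $C_D=3^{D/2}$. Take $B=T^l$, or $B=b\sum_{l<l_1}e^{-\delta l}T^lb$, and let $B_q$ be this operator for $L^q$. Translate a nearly extremal cube to the origin and extract a limit. This gives
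\begin{equation}\label{eq:band}
\limsup_q\|B_q\|\le C_D\sup\|B\|,
\end{equation}
where the supremum is over the tangent and trivial problems.

For these problems, $\|T^l\|\le C(1+K_0)$ by \eqref{eq:flat} and Lemma~\ref{lem:energy}. Fix $\delta>0$. By \eqref{eq:band} there is $l_2$ such that $\|T_q^{l_2}\|\le e^{\delta l_2/2}$ for large $q$. Hence $\|T_q^l\|\le C'e^{\delta l/2}$ for all $l$, with $C'$ independent of $q$. The series defining $L_\delta^{-1}$ thus converge uniformly, and \eqref{eq:band} yields
\[
\limsup_qK(L^q,\delta)\le C_DK_0 .
\]

This bound does not depend on $\delta$. Apply Theorem~\ref{th:cont} with $2\varepsilon=1/(2+C_DK_0)$, and choose $\delta=\delta_0$. For large $q$, we have $\Delta(L^q,\delta_0)\ge2\varepsilon$ and $h_q\le\delta_0^2$. So $\Delta(L^q,\gamma)\ge\varepsilon$ for $h_q/\delta_0\le\gamma\le\delta_0$, $\gamma>0$, and for larger $\gamma$ by monotonicity.
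\end{proof}

\begin{lemma}\label{lem:baire}
If $K(\cdot,0)$ is finite on a closed invariant set $\Sigma\subset\mathcal F$, then it is bounded on $\Sigma$.
\end{lemma}

\begin{proof}
Call a closed invariant subset of $\Sigma$ \emph{bad} if $K(\cdot,0)$ is unbounded on it. The intersection $\Sigma_*$ of a chain of bad sets is bad. Indeed, $\Sigma_*$ is the intersection of a decreasing sequence $(\Sigma_q)$ taken from the chain. Choose $L^q\in\Sigma_q$ with $K(L^q,0)\ge q$. This is a discretization with $h_q=0$, and its tangent problems lie in $\Sigma_*$. By Proposition~\ref{pr:local}, $K(\cdot,0)$ cannot be bounded on $\Sigma_*$.

If $\Sigma$ is bad, Zorn's lemma therefore gives a minimal bad set $\Sigma_0$. By Baire's theorem, one of the closed sets $\{K(\cdot,0)\le K_0\}\cap\Sigma_0$ has a nonempty interior $O$ in $\Sigma_0$. The set $O$ is invariant. By minimality, $K(\cdot,0)$ is bounded on $\Sigma_0\setminus O$. It is then bounded on $\Sigma_0$, a contradiction.
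\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Clearly (ii) implies (i). Under (i), $K(L^q,\gamma)\le C$ for each $\gamma\in(0,1]$ and large $q$. By lower semicontinuity, every tangent problem has $K(L,\gamma)\le C$, hence $K(L,0)\le C$. So (i) implies (iii).

The tangent and trivial problems form an invariant subset of $\mathcal F$, which is closed by a diagonal argument. So (iii) implies (iv) by Lemma~\ref{lem:baire}. Finally, (iv) implies (ii) by Propositions~\ref{pr:local} and~\ref{pr:full}.
\end{proof}

\section{Moving boundaries on the line}\label{sec:line}

\subsection{Proof of Theorem \ref{th:speed}}

\textbf{Tangent problems.} Consider discretizations of a motion as in (b), or a sequence of uniform motions. Let $L$ be a tangent problem. After translation and extraction, $e_q(n)=X_q(n)-x-sn\to0$ for some $x$ and $s$, and $J_n$ converges for each $n$. The limit of $J_n$ is $\lceil x+sn\rceil$ or $\lfloor x+sn\rfloor+1$, according to the sign of $e_q(n)$ for large $q$.

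Any bounded time window splits, for large $q$, into two intervals on each of which $e_q$ is convex or concave. So the number of switches between the two conventions is bounded independently of the window. Hence there is $n_0$ such that $L$ coincides with a uniform motion of speed $s$ for $n\le-n_0$, and with another one for $n\ge n_0$.

If $s\in\cS$, then $L$ satisfies the Kreiss-Lopatinskii condition. Indeed, \eqref{eq:flat} bounds the trace up to time $-n_0$, as well as $\|u^{-n_0}\|$. The next $2n_0$ steps are bounded operators. Then \eqref{eq:flat} applies again, with the initial datum $u^{n_0}$.

\smallskip
\textbf{Sufficiency.} With Theorem~\ref{th:main}, this proves the ``if'' part of (b). It also shows that a sequence of uniform motions whose speeds accumulate only in $\cS$ is strongly stable. Thus $K(\cdot,0)$ is bounded along its tail. It follows that $\cS$ is open, and that $K(\cdot,0)$ is bounded on the uniform motions with speed in a compact subset of $\cS$.

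\smallskip
\textbf{Necessity.} Let $s=\lim s(t_q)$, let $x\in\R$, and let $\Delta x_q\to0$. Take $\epsilon_q\to0$ with $\epsilon_q\gg\Delta x_q+|s(t_q)-s|$. Choose $x_0$ so that the boundary is at $x\pm\epsilon_q$ at the time step nearest to $t_q$. After translation, $e_q(n)$ has the sign $\pm$ for each fixed $n$ and large $q$. So every uniform motion of speed $s$ is a tangent problem for suitable grid positions, and Theorem~\ref{th:main} gives the ``only if'' part of (b).

In the same way, every uniform motion with speed in $\cI'$ is a pointwise limit of uniform motions with rational speeds in $\cI'$. Lower semicontinuity completes the proof of (a).\qed

\subsection{Normal modes for scalar schemes}

For scalar schemes, the set $\cS$ can be described by normal modes, at rational and irrational speeds alike. Consider a scalar multistep scheme satisfying the root condition. We write it $p*u=0$, where the finitely supported sequence $p$ on $\Z^2$ has Fourier transform $\det P$. Fix $s\in\cI$.

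In the convolution algebra of sequences supported in $\{|j|\le rn\}$, we have $p=\exp(-c)$, where
\[
c(n,j)=\frac1{2\pi n}\int_0^{2\pi}\tr A(\xi)^n\,e^{-ij\xi}\,d\xi\quad(n\ge1),\qquad c(0,0)=0 .
\]
Let $c_+$ and $c_-$ be the restrictions of $c$ to $\{j-sn\ge0\}$ and $\{j-sn<0\}$, and put $f_\pm=\exp(-c_\pm)$. Then $p=f_+*f_-$. This is a Wiener-Hopf factorization with respect to a half-plane, as in Spitzer \cite{Spi} and Helson and Lowdenslager \cite{HL}.

\begin{lemma}\label{lem:wh}
The sequences $f_\pm$ are summable, and $f_\pm^{-1}$ are summable on every strip $|j-sn|\le R$.
\end{lemma}

\begin{proof}
We first show that $c(n,j)=O(n^{-1-\kappa})$ on the strip, for some $\kappa>0$. By (H2) and a partition of unity, it is enough to consider integrals
\[
\int a(\xi)\big(\Lambda(\xi)e^{-is\xi}\big)^ne^{-i(j-sn)\xi}\,d\xi
\]
with $a$ smooth and supported in a small interval, since $A'$ contributes exponentially small terms. If $|\Lambda|\not\equiv1$, the analytic function $1-|\Lambda|^2\ge0$ has zeros of finite order, and the integral is $O(n^{-\kappa})$. Otherwise $\Lambda e^{-is\xi}=e^{i\varphi}$ with $\varphi$ real analytic. By (H3), $\varphi$ is not constant, and van der Corput's lemma gives $O(n^{-\kappa})$ again.

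So $c$ is summable on the strip. The quantity $j-sn$ adds under convolution, and has a fixed sign on the support of $c_\pm$. Hence the $\ell^1$ norms of $f_\pm$ and $f_\pm^{-1}$ on the strip are at most the exponential of that of $c$. Finally, the identities $f_\pm=p*f_\mp^{-1}$ show that $f_\pm$ are supported in a strip.
\end{proof}

Consider a uniform motion of speed $s$, and set $\iota=j-J_n$. Suppose that the rule, written as $\mathsf Lu=0$ for the scalar unknown, imposes $u=0$ for $\iota<0$ and coincides with $p*u=0$ for $\iota\ge m$. Each set $\{\iota\ge m_1\}$ is a half-plane of slope $s$. Therefore convolution by $f_+^{\pm1}$ at a point involves only points with smaller or equal $\iota$. Convolution by $f_-^{\pm1}$ involves only points with larger or equal $\iota$.

Fix $m'>m$ large. On the strip $0\le\iota<m'$, define
\[
Vu=\mathsf Lu\quad\text{for }\iota<m,\qquad Vu=f_+*u\quad\text{for }m\le\iota<m'.
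\]
A \emph{mode} is a bounded nonzero solution of $Vu=0$ on the part $n\le0$ of the strip. For $s=0$, the equation $f_+*u=0$ selects the stable roots of the characteristic equation, and modes play the role of eigenvalues and generalized eigenvalues. For a totally upwind scheme and $s\le0$, one has $f_+=p$, and $V$ is a finite recurrence.

\begin{thrm}\label{th:modes}
The speed $s$ belongs to $\cS$ if and only if no uniform motion of speed $s$ has a mode.
\end{thrm}

\begin{proof}
Let $u$ vanish for $\iota<0$ and for $n\ll0$. On $\{\iota\ge m\}$ we have $\mathsf Lu=f_-*(f_+*u)$ and $f_+*u=f_-^{-1}*\mathsf Lu$. So $\mathsf Lu$ vanishes for $\iota\ge m'$ if and only if $f_+*u$ does. In that case $\|\mathsf Lu\|$ and $\|Vu\|$ are comparable, by Lemma~\ref{lem:wh}. In view of \eqref{eq:flat}, the Kreiss-Lopatinskii condition is thus equivalent to the boundedness on $\ell^2$ of the causal inverse $V^{-1}$.

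The block entries of $V$ are bounded by a summable function of the time difference. Such a matrix is invertible on $\ell^2$ if and only if it is invertible on $\ell^\infty$, and its inverse is then of the same type \cite[Section 2.5]{RRS}.

Suppose that $V^{-1}$ is bounded on $\ell^2$. Extend a mode $u$ by zero for $n>0$. Then $Vu$ is bounded and supported in $n>0$. So $u=V^{-1}Vu$ vanishes for $n\le0$, which is absurd.

Suppose that $V^{-1}$ is not bounded on $\ell^2$. Its absolute row sums are then unbounded, since otherwise it would be an inverse of $V$ on $\ell^\infty$. So there are finitely supported $g_q$ with $|g_q|\le1$, and times $n_q$, such that $u_q=V^{-1}g_q$ satisfies
\[
|u_q^{n_q}|=\max_{n\le n_q}|u_q^n|\to\infty .
\]
Divide by this number and translate $n_q$ to $0$. Along a subsequence, the translated problems converge to a uniform motion of speed $s$. By dominated convergence, the solutions converge to a mode of it.
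\end{proof}

\subsection{Inverse Lax-Wendroff procedure}

In the full inverse Lax-Wendroff procedure, the ghost values are computed from the boundary datum alone, to any order. For zero data this is the Dirichlet rule, which corresponds to $m=0$. Then $V$ is the convolution by $f_+$ on the strip, and its inverse is bounded by Lemma~\ref{lem:wh}. Thus $\cS=\cI$. With Theorems~\ref{th:speed} and~\ref{th:main}, this extends to moving boundaries the stability of Dirichlet conditions proved by Goldberg and Tadmor \cite{GT}.

\begin{coro}
Consider any explicit scalar multistep scheme satisfying the root condition, for instance the leap-frog scheme. With the full inverse Lax-Wendroff procedure, it is strongly stable and satisfies the semigroup estimate for every motion as in Theorem~\ref{th:speed}(b).
\end{coro}

\subsection{Beam-Warming scheme}

The simplified procedure behaves differently. Take the Beam-Warming scheme with Courant number $\lambda=9/10$:
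\[
U^{n+1}_j=a_0U^n_j+a_1U^n_{j-1}+a_2U^n_{j-2},\qquad(a_0,a_1,a_2)=(0.055,\ 0.99,\ -0.045).
\]
It is applied at all $j\ge J_{n+1}$, with the second order simplified inverse Lax-Wendroff ghost values
\[
U^n_j=g^n+(j-X(n))\big(U^n_{J_n+1}-U^n_{J_n}\big),\qquad j<J_n .
\]
Let $\cI=[-1/2,1/2]$. The boundary is an inflow boundary at all these speeds.

\begin{prop}
For this scheme, $0\in\cS$ but $-1/3\notin\cS$.
\end{prop}

\begin{proof}
Let $g=0$ and $-1/2\le s\le0$. Put $\mathsf d^n=U^n_{J_n+1}-U^n_{J_n}$ and $\mathsf e^n=U^n_{J_n}-\sigma_n\mathsf d^n$. For $j\le J_n+1$,
\[
U_j^n=(j-X(n))\,\mathsf d^n+\mathsf e^n\,1_{j\ge J_n}.
\]
The scheme is exact on affine functions. So one step multiplies the vector $(\mathsf e,\mathsf d)^T$ by
\[
G_\sigma=\begin{pmatrix}a_0-\sigma a_1&s-\lambda\\a_1&1\end{pmatrix}\ \text{ if }J_{n+1}=J_n,\qquad
G'_\sigma=\begin{pmatrix}-\sigma a_0&s-\lambda\\a_0&1\end{pmatrix}\ \text{ if }J_{n+1}=J_n-1,
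\]
where $\sigma=\sigma_{n+1}$.

For $s=0$ and $\sigma\in[0,1]$, we have $|\det G_\sigma|=|0.946-0.99\sigma|<1$. The characteristic polynomial of $G_\sigma$ equals $0.891$ at $1$ and $3.001-1.98\sigma>0$ at $-1$. So both eigenvalues lie in the open unit disk. Each further unknown solves a scalar recurrence with coefficient $a_0\in(0,1)$, forced by its left neighbours. Square summable data therefore give square summable traces, and $0\in\cS$.

For $X(n)=-n/3$, three steps give the matrix $G'_0G_{2/3}G_{1/3}$. Its trace is $-1.1330\ldots$ and its determinant is $0.0395\ldots$ The characteristic polynomial is negative at $-1$, so there is an eigenvalue less than $-1$. The trace grows exponentially, and $-1/3\notin\cS$.
\end{proof}

This closure thus passes the frozen test for every offset, and it is strongly stable for slow motions. Yet strong stability fails, for suitable grid positions, as soon as the boundary recedes at some instant at one third of a cell per step.

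\section{Future directions}

The main restriction of this work is (H2), which leaves out multidimensional systems with a conical crossing at the zero frequency. There the stable subspace is discontinuous, and the low frequencies need a separate analysis that involves the boundary condition of the continuous problem. Variable coefficients, implicit schemes and corners are not treated either. On the practical side, Theorem~\ref{th:cont} is obtained by compactness and gives no value for $\delta_0$. An explicit modulus of continuity would allow the Kreiss-Lopatinskii condition to be certified from a computation at a single positive damping, for all slopes at once.

\end{document}
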